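\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\mai}{\mathbf{i}}
\newcommand{\surf}{\mathbf{S}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\Hodge}{\mathcal{H}}
\newcommand{\Str}{\mathcal{S}}
\newcommand{\Stap}{\operatorname{Stab}^\circ}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\divi}{\operatorname{div}}
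\newcommand{\lcm}{\operatorname{lcm}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\setminus}{\smallsetminus}

\title{Algebraic cycles and homotopy groups of stability spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the lowest degree in which the space of stability conditions on the 3-Calabi-Yau
category of a closed surface of genus $g\geq3$ has non-zero homotopy.
Its principal component is $(2g-5)$-connected, and $\pi_{2g-4}$ has infinite rank.
This component is the universal cover of the principal stratum of holomorphic quadratic
differentials. The non-trivial spheres are explicit, and they are detected by the locus of
products of two abelian differentials.

In the presence of poles, hyperelliptic loci take over this role.
For a marked surface of positive genus with $\aleph$ triangles, having either one boundary
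component with an even number of marked points or two with equally many, we show that
$\pi_{\aleph-2}$ of the stability space has infinite rank.
For zeros of large order, the same cycles detect the first non-zero homotopy group,
in every positive genus.

\bigskip\noindent
\emph{Key words:} stability condition, quadratic differential, Abel-Jacobi map,
homotopy group, hyperelliptic locus
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the higher homotopy groups of the spaces of stability conditions
attached to surfaces. We prove that these groups vanish in an explicit range, and we construct
algebraic cycles on which they are non-zero.
For a closed surface the two results meet, and so give the exact connectivity of the
stability space in every genus $g\geq3$.

\subsection{Stability spaces of surfaces}

Let $\surf$ be an unpunctured marked surface of genus $g$, with $b$ boundary components and $m$
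marked points. Its triangulations have
\[
  \aleph=4g-4+2b+m
\]
triangles. Bridgeland-Smith \cite{BS} described the principal component $\Stap(\surf)$ of the
space of stability conditions \cite{B} on the associated 3-Calabi-Yau category by means of
quadratic differentials with $\aleph$ simple zeros.
King-Qiu \cite{KQ} identified $\Stap(\surf)$ with a space of framed differentials, and used
cluster exchange groupoids to compute its fundamental group; see \cite{Q} for the punctured case.
Their method stops at $\pi_1$, and they left contractibility open.
Haiden \cite{H} later constructed a 3-Calabi-Yau category for a closed surface $\surf$.
In that case $\Stap(\surf)$ covers the principal stratum of holomorphic quadratic differentials.

Contractibility of these spaces is a form of the $K(\pi,1)$ conjecture of
Kontsevich-Zorich \cite{KZ}, which Chen-Huang-Qiu-Yu have recently disproved.
They treat genus one in \cite{CHQY1}. In \cite{CHQY2} they treat, among others, the principal
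strata of abelian differentials and the spaces $\Stap(\surf)$ with $g\geq3$, $b=1$ and $m$ odd.
Their arguments are by contradiction, and leave two basic questions:
in which degree does contractibility first fail, and what geometry is responsible?

Our main result answers both questions for closed surfaces (Theorem~\ref{thm:closed}).
If $\surf$ is closed of genus $g\geq3$, then
\[
  \pi_j\Stap(\surf)=0\quad\text{for } j<2g-4,
  \qquad
  \pi_{2g-4}\Stap(\surf)\ \text{ has infinite rank.}
\]
The classes in degree $2g-4$ are detected by the differentials that factor as $\phi=\alpha\beta$,
for holomorphic 1-forms $\alpha$ and $\beta$.
In particular, this locus has a cohomology class that does not come from the fundamental group of the
stratum (Corollary~\ref{cor:moduli}).

Call a surface with boundary \emph{balanced} if $b=1$ and $m$ is even, or if $b=2$ and the two
boundary components carry equally many marked points.
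For balanced $\surf$ of any positive genus, we show that $\pi_{\aleph-2}\Stap(\surf)$ has infinite rank
(Theorem~\ref{thm:bordered}). Here the cycles are hyperelliptic loci.
The construction applies equally to differentials with $r$ zeros of any common order.
When this order is large and $r\geq2g+2$ is even, the first non-zero homotopy group is
exactly $\pi_{r-2}$ (Theorem~\ref{thm:large}).

\subsection{Abel-Jacobi fibres and algebraic cycles}

Up to homotopy, each of these spaces is a fibre $X$ of a lifted Abel-Jacobi map
\[
  \rho\colon\Teich\to H_1(\Sigma;\RR),
\]
where $\Teich$ is the Teichm\"uller space of a closed surface $\Sigma$ marked at the zeros and poles.
This is Veech's holonomy map \cite{V} in algebraic form.
There are three things to prove: (1) the homology of $X$ vanishes in low degrees,
(2) $X$ is simply connected, and (3) certain spheres in $X$ are not null-homologous.

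For (1), we study the complement of $X$, which is the union of the preimages of open half-spaces.
By Hodge theory, a half-space corresponds to an abelian differential $\omega$, and its defining
function becomes a relative period of $\omega$.
Moving the marked points and the zeros of $\omega$ vertically will decrease this period,
unless many vertical saddle connections stand in the way.
A dimension count then gives a vanishing range for arbitrary orders of zeros and poles
(Theorem~\ref{thm:vanish}).
The deformations are those of Minsky-Weiss \cite{MW}.
The count is in the spirit of Fox-Neuwirth \cite{FN}, and the use of half-spaces is in the spirit
of Bestvina-Brady \cite{BB}.

For (2), we use plane sections of linear systems. This method is due to Zariski and
Dolgachev-Libgober \cite{DL}, and was developed by Shimada \cite{Sh}.
The Abel-Jacobi map was applied to fundamental groups of strata by Walker \cite{W}, and
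Salter \cite{Sa} proved the analogue of (2) for abelian differentials with many simple zeros.
We give a proof because we need the range $g\geq3$.

The spheres in (3) are relatives of those that Hattori \cite{Ha} found in generic hyperplane
arrangements. The ones used for balanced surfaces lie in the local arrangements of \cite{CHQY1}.
Such spheres are easy to write down near the boundary of a stratum.
The difficulty is to see that they survive in the whole space, and this is the purpose of the
algebraic cycles: each sphere meets a suitable one transversally in a single point.

Note that we do not find the exact connectivity for simple zeros when $\surf$ has boundary and
$g\geq2$. For balanced $\surf$, our results place the first non-zero homotopy group in a degree between
$\aleph-2g$ and $\aleph-2$. For the other surfaces they give only the lower bound.

\section{Abel-Jacobi fibres}\label{sec:AJ}

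\subsection{Marked strata}\label{sec:strata}

Homology has integer coefficients unless stated otherwise.
Let $\Sigma$ be a closed oriented surface of genus $g\geq1$, with distinct marked points
$s_1,\dots,s_N$. A \emph{signature} is a list of integers $(a_1,\dots,a_N)$ with sum $4g-4$,
and $a_i$ is called the \emph{order} of $s_i$.
We always assume that some $a_i$ is odd or negative.

The Teichm\"uller space $\Teich$ of $(\Sigma,s_1,\dots,s_N)$ is a contractible complex manifold of
dimension $3g-3+N$. A point $x\in\Teich$ gives a pointed curve $C$, with canonical bundle $K$,
and a line bundle
\[
  L_x=\mathcal{O}\big(\textstyle\sum a_is_i\big)\otimes K^{-2}\in\Pic^0(C).
\]
Abel's theorem identifies $\Pic^0(C)$ with $H_1(\Sigma;\RR)/H_1(\Sigma)$.
For a 1-chain $\gamma$, the bundle $\mathcal{O}(\partial\gamma)$ corresponds to the real class $c$ such
that $\int_c\alpha=\int_\gamma\alpha$ for all $\alpha\in H^0(K)$.
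We fix a lift
\[
  \rho\colon\Teich\to H_1(\Sigma;\RR)
\]
of the smooth map $x\mapsto L_x$.

\begin{definition}
A \emph{marked stratum} of the given signature is a fibre $X=\rho^{-1}(\lambda)$ with
$\lambda\in H_1(\Sigma)$.
\end{definition}

The union of the marked strata is the set of $x$ for which $\sum a_is_i$ is the divisor of a quadratic
differential. It is thus the preimage in $\Teich$ of the usual projectivised stratum, and is a complex
analytic subset. The differentials themselves form a $\CC^*$-bundle $Q(X)\to X$.

Let $\tau$ be the mapping class obtained by pushing $s_i$ around a loop with class $\nu\in H_1(\Sigma)$.
Following $L_x$ along this motion, we see that
\begin{equation}\label{eq:push}
  \rho\circ\tau=\rho+a_i\nu .
\end{equation}
In particular, if there is a simple zero, then all the marked strata are isomorphic.

\subsection{The Hodge bundle}\label{sec:hodge}

Let $\Hodge$ be the space of pairs $(x,\omega)$, where $x\in\Teich$ and $0\neq\omega\in H^0(K)$.
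Sending $\omega$ to $[\Im\omega]$ gives a diffeomorphism
\begin{equation}\label{eq:hodge}
  \Hodge\cong\Teich\times\big(H^1(\Sigma;\RR)\setminus0\big).
\end{equation}
For a marked stratum $X=\rho^{-1}(\lambda)$, define $h\colon\Hodge\to\RR$ by
\[
  h(x,\omega)=\big\langle[\Im\omega],\,\rho(x)-\lambda\big\rangle .
\]

Write $P\subset C$ for the set consisting of the marked points and the zeros of $\omega$.
It has at most $M=N+2g-2$ elements, and $\dim_\CC\Hodge=2g+M-1$.
Fixing the orders of $\omega$ at the marked points, and the orders of its other zeros, divides $\Hodge$
into finitely many locally closed complex submanifolds, which we call \emph{abelian strata}.
On an abelian stratum with $|P|=k$, the class of $\omega$ in $H^1(C,P;\CC)\cong\CC^{2g+k-1}$
is a local coordinate (the \emph{period coordinate}).

Define integers $w_y$, for $y\in P$, by
\begin{equation}\label{eq:weights}
  \sum_{y\in P}w_y\,y=\sum a_is_i-2\divi\omega .
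\end{equation}
By our assumption on the signature, they are not all zero.

\begin{lemma}\label{lem:period}
On each abelian stratum there is a locally constant class $\gamma\in H_1(C,P)$, with boundary
$\sum w_y\,y$, such that $h=\Im\int_\gamma\omega$.
Consequently $\rho$ is a submersion, and $X$ is a complex submanifold of dimension $2g-3+N$.
\end{lemma}

\begin{proof}
The divisor \eqref{eq:weights} represents $L_x$, and $\rho(x)-\lambda$ is a lift of $L_x$.
Hence there is exactly one class $\gamma$ with this boundary such that
$\int_\gamma\alpha=\int_{\rho(x)-\lambda}\alpha$ for all $\alpha\in H^0(K)$.
It varies continuously, so it is locally constant.

As $\partial\gamma\neq0$, there is a tangent vector to the abelian stratum that fixes the absolute periods
of $\omega$ and changes $\Im\int_\gamma\omega$.
By \eqref{eq:hodge}, it follows that no non-zero class in $H^1(\Sigma;\RR)$ annihilates the image
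of $d\rho$.
\end{proof}

\subsection{Stability conditions}\label{sec:stab}

To an unpunctured marked surface $\surf$, with $m_1,\dots,m_b$ marked points on its boundary components,
we attach the signature
\[
  (1^{\aleph},-m_1-2,\dots,-m_b-2).
\]
To a closed surface of genus $g\geq2$ we attach $(1^{4g-4})$.
The following is all that we need about the corresponding categories.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item \cite[Thm~4.13]{KQ} If $\surf$ has boundary, then the principal component $\Stap(\surf)$ of the
stability space of the Ginzburg algebra of a triangulation is isomorphic to a component of the space of
quadratic differentials of this signature, framed by $\surf$ decorated with the zeros.
\item \cite[Thm~1.1]{H} If $\surf$ is closed, then a component $\Stap(\surf)$ of the stability space of the
3-Calabi-Yau category $\mathcal{C}_{g,0}$ is isomorphic to the space of quadratic differentials of this
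signature, with a marking and a homotopy from the horizontal foliation to a fixed line field.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:stab}
If the marked stratum $X$ attached to $\surf$ is connected and simply connected, then $\Stap(\surf)$ is
homotopy equivalent to $X$.
\end{lemma}

\begin{proof}
In both cases of Theorem~\ref{thm:known}, a point of $\Stap(\surf)$ is a point of $Q(X)$ together with
discrete data. Thus $\Stap(\surf)$ is a connected covering space of $Q(X)$, and its $\CC$-action lifts the
rescaling of differentials. This action is free, because no non-zero shift fixes a stability condition.
The quotient is a connected covering space of $X$, and so equals $X$.
Hence $\Stap(\surf)$ is a principal $\CC$-bundle over $X$.
\end{proof}

\section{Connectivity of marked strata}\label{sec:conn}

\subsection{Vertical deformations}

Fix $(x,\omega)\in\Hodge$. A \emph{vertical saddle connection} is a segment of a leaf of $\ker\Re\omega$
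that meets $P$ precisely in its endpoints. There are finitely many of these.
We orient each one upwards, from $e^-$ to $e^+$, and write $|e|$ for its length.
Put
\[
  \Omega=\big\{f\colon P\to\RR \ \big|\ |e|+f(e^+)-f(e^-)>0\ \text{ for all } e\big\}
  \big/\,\text{constants}.
\]
This is a convex open neighbourhood of $0$ in $\RR^{k-1}$, where $k=|P|$.

Let $\Str$ be the component of the abelian stratum through $(x,\omega)$, and let $\widetilde{\Str}$ be its
universal cover. Periods define a submersion
\[
  \pi\colon\widetilde{\Str}\to V=H^1(C,P;\RR)\times H^1(\Sigma;\RR),
  \qquad \pi=\big([\Re\omega],[\Im\omega]\big).
\]
The next lemma is a case of a theorem of Minsky-Weiss \cite{MW}. We include a short proof.

\begin{lemma}\label{lem:convex}
The connected component of the fibre of $\pi$ through a lift of $(x,\omega)$ is homeomorphic to $\Omega$.
On it, $h$ is the affine function
\[
  f\mapsto h(x,\omega)+\sum_{y\in P} w_yf(y).
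\]
\end{lemma}

\begin{proof}
Given $f\in\Omega$, choose $\theta\in(0,1)$ with $\theta|e|+f(e^+)-f(e^-)>0$ for all $e$.
Take disjoint open discs $D_y$ about the points $y\in P$.
If they are small enough, then each upward segment in $C\setminus P$ from $D_y$ to $D_{y'}$ has length
$\ell$ satisfying
\[
  \theta\ell+f(y')-f(y)\geq0 .
\]
Otherwise, on shrinking the discs, a sequence of offending segments would converge to a chain of vertical
saddle connections, contradicting the choice of $\theta$.

For $q\in C\setminus P$, let $F_0(q)$ be the supremum of $\min f$ and of the numbers $f(y)-\theta\ell$,
taken over all upward segments of length $\ell\geq0$ from some $D_y$ to $q$.
Then $F_0=f(y)$ on $D_y$, and $F_0$ decreases at rate at most $\theta$ in the upward direction.
Convolving with a small bump function in flat charts, we obtain a smooth function $F$ that equals $f(y)$ near
each $y$ and has vertical derivative at least $-\theta$.

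For $t\in[0,1]$, the closed form $\omega+\mai t\,dF$ agrees with $\omega$ near $P$, and elsewhere its real and
imaginary parts form a positive basis. It therefore defines a path in $\Str$.
This path is straight in period coordinates, and its vertical foliation is constant.
The endpoints of the lifted paths give an open embedding of $\Omega$ into the fibre of $\pi$.
The image is also closed, because some saddle connection shrinks to length zero as $f$ approaches
$\partial\Omega$. The formula for $h$ follows from Lemma~\ref{lem:period}.
\end{proof}

\subsection{Homology}

Differentials with vertical saddle connections are dense, so we need the following form of dimension count.

\begin{lemma}\label{lem:dim}
Let $\mathcal{F}$ be a sheaf of abelian groups on $\RR^n$ whose stalks vanish outside a countable union of
linear subspaces of dimension at most $d$. Then $H^p_c(\RR^n;\mathcal{F})=0$ for $p>d$.
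\end{lemma}

\begin{proof}
Compactly supported cohomology commutes with filtered colimits, so we may assume that $\mathcal{F}$ is
generated by finitely many local sections.
By the long exact sequence, we may further assume that it is generated by one section, over an open set $O$.
The support of this section is closed in $O$, and $\mathcal{F}$ is extended by zero from it.
The support is locally compact, and has covering dimension at most $d$ by the countable sum theorem.
The claim follows.
\end{proof}

\begin{definition}\label{def:kappa}
Let $\kappa$ be the largest number of blocks in a partition of $\{1,\dots,N\}$ for which the sum of the $a_i$
over each block is even and non-negative.
\end{definition}

\begin{proposition}\label{pp:half}
Let $U=\{h<0\}\subset\Hodge$. Then $H_i(\Hodge,U)=0$ for $i<M-\kappa$.
\end{proposition}

\begin{proof}
Write $A=\{h\geq0\}$. We first work on a component $\Str$ of an abelian stratum with $|P|=k$, and let
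$\widetilde{A},\widetilde{U}\subset\widetilde{\Str}$ be the preimages of $A$ and $U$.

Consider the compactly supported Leray spectral sequence of $\pi\colon\widetilde{A}\to V$.
By Lemma~\ref{lem:convex}, a stalk of $R^q\pi_!\ZZ$ is a direct sum of groups
$H^q_c(\Omega\cap\{h\geq0\})$, one for each component of the fibre.
If $h$ takes a negative value on $\Omega$, then this group vanishes for all $q$, because $\Omega$ and
$\Omega\cap\{h<0\}$ are both non-empty, open and convex.
Otherwise it is non-zero only for $q=k-1$.

Suppose that $h\geq0$ on $\Omega$. Let $G$ be the graph with vertex set $P$ whose edges are the vertical
saddle connections. Every function that is constant on the components of $G$ lies in $\Omega$.
Hence the $w_y$ sum to zero over each component.
As $w_y<0$ when $y$ is not a marked point, each component contains a marked point.
By \eqref{eq:weights}, the orders of its marked points have an even non-negative sum.
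So $G$ has at most $\kappa$ components, and a spanning forest has at least $k-\kappa$ edges.
These edges are linearly independent in $H_1(C,P)$, and $\Re\omega$ vanishes on them.

Thus the stalks of $R^{k-1}\pi_!\ZZ$ vanish outside a countable union of subspaces of $V$ of codimension at
least $k-\kappa$. Since $\dim_\RR\Str=\dim V+k-1$, Lemma~\ref{lem:dim} gives
\[
  H^n_c(\widetilde{A})=0\quad\text{for } n>\dim_\RR\Str-(k-\kappa).
\]
By Poincar\'e duality, $H_i(\widetilde{\Str},\widetilde{U})=0$ for $i<k-\kappa$.
The Cartan-Leray spectral sequence gives the same vanishing for $(\Str,U\cap\Str)$.
Applying duality again,
\[
  H^n_c(A\cap\Str)=0\quad\text{for } n>2(2g+k-1)-(k-\kappa)=4g-2+k+\kappa .
\]

Finally, filter $A$ by the closed sets $\{|P|\leq k\}$. Since $k\leq M$, we obtain $H^n_c(A)=0$ for
$n>4g-2+M+\kappa$. As $\dim_\RR\Hodge=4g-2+2M$, duality on $\Hodge$ completes the proof.
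\end{proof}

\begin{theorem}\label{thm:vanish}
Every marked stratum $X$ has the homology of a point in degrees less than $N-\kappa-2$.
\end{theorem}

\begin{proof}
By \eqref{eq:hodge}, the projection $U\to\Teich\setminus X$ is a bundle of open half-spaces, and so is a
homotopy equivalence. By Lemma~\ref{lem:period}, $X$ has trivial normal bundle of real rank $2g$ in the
contractible manifold $\Teich$. Hence, for $j\geq0$,
\[
  H_j(X)\cong H_{j+2g}(\Teich,\Teich\setminus X)\cong H_{j+2g-1}(U).
\]
If $j<N-\kappa-2$, then $j+2g<M-\kappa$. By Proposition~\ref{pp:half}, the last group is then
$H_{j+2g-1}(\Hodge)=H_{j+2g-1}(S^{2g-1})$.
\end{proof}

\subsection{Fundamental groups}

From now on the signature is
\begin{equation}\label{eq:sig}
  (a^r,-d_1,\dots,-d_b),\qquad a>0,\quad d_i>0,\quad b\geq0 .
\end{equation}
We write $z_1,\dots,z_r$ for the zeros and $p_1,\dots,p_b$ for the poles.
In this subsection we also assume that $r\geq2g+2$.

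For a curve $C$ with $b$ marked poles, let $\Conf\subset\Sym^rC$ be the set of reduced divisors that avoid the
poles. For a line bundle $L$ of degree $r$, put $Y_L=|L|\cap\Conf$, where $|L|\cong\mathbb{P}^{r-g}$.
We stratify $\Sym^rC$ by the multiplicities of a divisor at the poles and at its other points.
This is a Whitney stratification, and it is locally a product as the pointed curve varies.
Call a plane in $|L|$ \emph{good} if it is transverse, in $\Sym^rC$, to every stratum.

\begin{lemma}\label{lem:plane}
For every $L$, the good planes form a non-empty Zariski open subset of the Grassmannian.
For any good plane $\Pi$, the map $\pi_1(\Pi\cap Y_L)\to\pi_1(Y_L)$ is an isomorphism.
\end{lemma}

\begin{proof}
Take a stratum whose divisors have $k$ distinct points $y_1,\dots,y_k$ away from the poles.
It has dimension $k$. The differential of its map to $\Pic^r(C)$ has cokernel dual to $H^0(K-\sum y_i)$,
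and kernel of dimension $h^0(\sum y_i)-1$.

If $k\geq2g-1$, the map is a submersion, so the stratum is transverse to $|L|$.
If $k\leq2g-2$, then $h^0(\sum y_i)\leq g$, so the stratum meets $|L|$ in dimension at most
$g-1\leq\dim|L|-3$. Hence a general plane is good, by Bertini's theorem.

The second claim holds for a general plane by Zariski's theorem \cite{HL}.
The good planes form a connected family, over which the pairs $(\Pi,\Pi\cap Y_L)$ are locally trivial by
Thom's isotopy lemma. So it holds for all of them.
\end{proof}

\begin{lemma}\label{lem:family}
Consider a holomorphic family of data $(C,p_1,\dots,p_b,L)$ over a contractible complex manifold $B$.
Let $Y\to B$ be the resulting family, with fibres $Y_t=Y_{L_t}$.
Then $\pi_1(Y_t)\to\pi_1(Y)$ is an isomorphism for every $t\in B$.
\end{lemma}

\begin{proof}
Suppose first that $B$ is a ball small enough to carry a family of good planes.
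Let $Y'\subset Y$ be the union of the plane sections.
By the isotopy lemma, $Y'\to B$ is a trivial fibre bundle. Choose a section, and put $G=\pi_1(Y')$.
Lemma~\ref{lem:plane} identifies each $\pi_1(Y_t)$ with $G$.

Both $Y$ and $Y'$ are submersive over $B$. So a path or homotopy in one fibre of $Y$ can be moved into all
nearby fibres, by a motion that preserves $Y'$ and the section.
It follows that the universal covers of the fibres fit together into a $G$-covering of $Y$.
Its monodromy is a left inverse of $G\to\pi_1(Y)$.
On the other hand, cut any loop in $Y$ into short arcs, and join each arc to the section by a continuous
family of paths in the fibres. This writes the loop as a product of loops in fibres, so $G\to\pi_1(Y)$ is
onto. The lemma thus holds for small balls.

In general, this shows that the covering spaces of $Y$ over open subsets of $B$ form a locally constant stack
on $B$, whose stalk at $t$ is the category of covering spaces of $Y_t$.
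Since $B$ is contractible, the stack is constant, which is the claim.
\end{proof}

\begin{proposition}\label{pp:pi1}
If $r\geq2g+2$, then each component of a marked stratum of signature \eqref{eq:sig} is simply connected.
\end{proposition}

\begin{proof}
Fix the pointed curve, and apply Lemma~\ref{lem:family} with $B$ the universal cover of $\Pic^r(C)$.
Then $Y$ is a covering space of $\Conf$. Hence $\pi_1(Y_L)\to\pi_1(\Conf)$ is injective for every $L$.

Now let $B$ be the Teichm\"uller space of $(\Sigma,p_1,\dots,p_b)$, and let $\mathcal{C}\to B$ be the bundle
with fibre $\Conf$. Then $\pi_1(\mathcal{C})=\pi_1(\Conf)$, and $\Teich$ is the universal cover of
$\mathcal{C}$. The $a$-th roots of $K^2(\sum d_ip_i)$ form a trivial covering of $B$.
Each sheet $L$ gives a subspace $Y\subset\mathcal{C}$ as in Lemma~\ref{lem:family}, and the components of the
marked strata are the components of the preimages of these subspaces.
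The fundamental group of such a component is the kernel of $\pi_1(Y)\to\pi_1(\mathcal{C})$.
It is trivial, by Lemma~\ref{lem:family} and the previous paragraph.
\end{proof}

\begin{corollary}\label{cor:conn}
Let $r\geq2g+2$ and $c=\lfloor(4g-4)/\lcm(2,a)\rfloor$.
Then every marked stratum of signature \eqref{eq:sig} is $(r-c-3)$-connected.
\end{corollary}

\begin{proof}
In a partition as in Definition~\ref{def:kappa}, at most $b$ blocks contain a pole.
Each of the other blocks has sum at least $\lcm(2,a)$, and the total is $4g-4$.
Hence $\kappa\leq b+c$, and so $N-\kappa-2\geq r-c-2\geq2$.
Now combine Theorem~\ref{thm:vanish}, Proposition~\ref{pp:pi1} and the Hurewicz theorem.
\end{proof}

\section{Homotopy groups via algebraic cycles}\label{sec:cycles}

A closed complex submanifold of codimension $c$ in $X$ gives a homomorphism $H_{2c}(X)\to\ZZ$, by
intersection. We use two kinds of such submanifolds to detect spheres.

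\subsection{Products of abelian differentials}\label{sec:products}

Let $g\geq3$ and $k=2g-2$, and let $X$ be a marked stratum of signature $(1^{2k})$.
It has dimension $6g-7$. Let $Z\subset X$ be the locus where $z_1+\dots+z_k$ is a canonical divisor.
The remaining zeros then form a canonical divisor too. Thus $Z$ consists of the differentials
\[
  \phi=\alpha\beta,\qquad \alpha,\beta\in H^0(K),
\]
for which $z_1,\dots,z_k$ are the zeros of $\alpha$.
Locally it is parametrised by the curve and two points of $|K|$.
So $Z$ is a closed complex submanifold of dimension $5g-5$, that is, of codimension $g-2$, and it is
submersive over the Teichm\"uller space of $\Sigma$.

Choose a lift $\rho'\colon\Teich\to H_1(\Sigma;\RR)$ of $\mathcal{O}(z_1+\dots+z_k)\otimes K^{-1}$.
Then $Z$ is the disjoint union of the closed submanifolds
\[
  Z_\mu=X\cap(\rho')^{-1}(\mu),\qquad \mu\in H_1(\Sigma).
\]
The local model for our intersection is the following piece of linear algebra.

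\begin{lemma}\label{lem:quadric}
Let $\mathcal{Q}=\{v\in\CC^k\mid\sum v_i^2=0,\ \Re v_i>0\text{ for all }i\}$, and let
$S\subset\mathcal{Q}$ be the subset where $\Re v=(1,\dots,1)$.
Then $S$ is a sphere of dimension $k-2$.
If $\Lambda\subset\CC^k$ is an isotropic subspace of dimension $k/2$, then $S$ and
$\Lambda\cap\mathcal{Q}$ meet in exactly one point, transversally in $\mathcal{Q}$.
\end{lemma}

\begin{proof}
The equation $\sum v_i^2=0$ says that $\Re v$ and $\Im v$ are orthogonal and of equal length.
So $\Re\colon\mathcal{Q}\to\RR_{>0}^k$ is a bundle of $(k-2)$-spheres, and $S$ is a fibre.
A purely imaginary isotropic vector is zero, so $\Re\colon\Lambda\to\RR^k$ is an isomorphism.
Thus $\Lambda\cap\mathcal{Q}$ is a section of this bundle.
\end{proof}

\begin{proposition}\label{pp:products}
There are maps $\sigma_\nu\colon S^{2g-4}\to X$, for $\nu\in H_1(\Sigma)$, with intersection numbers
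\[
  \sigma_\nu\cdot Z_\mu=\pm\delta_{\mu\nu}.
\]
\end{proposition}

\begin{proof}
We first construct a sphere that meets $Z$ once, working on a fixed curve $C$.
Choose $\omega_0\in H^0(K)$ with simple zeros $x_1,\dots,x_k$, and coordinates $t_i$ at $x_i$ such that
$\omega_0=t_i\,dt_i$. Choose splittings
\[
  H^0(K)=\CC\omega_0\oplus W_1,\qquad H^0(K^2)=\omega_0H^0(K)\oplus W_2 .
\]
For $\psi\in H^0(K^2)$, put $u_i(\psi)=\Res_{x_i}(\psi/\omega_0)$, so that $\psi=(u_i+O(t_i))\,dt_i^2$.
The map $u$ has kernel $\omega_0H^0(K)$, and $\dim W_2=k-1$.
By the residue theorem, $u$ therefore identifies $W_2$ with the hyperplane $\sum u_i=0$ in $\CC^k$.

Similarly, write $\eta=(\eta_i+O(t_i))\,dt_i$ for $\eta\in W_1$.
The map $\eta\mapsto(\eta_i)$ is injective, and its image $\Lambda$ has dimension $g-1=k/2$.
Moreover $\Lambda$ is isotropic, because $\sum\eta_i^2=\sum u_i(\eta^2)=0$.

Consider the slice $\omega_0^2+W_2$, viewed in $\mathbb{P}H^0(K^2)$.
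Let $\mathcal{Q}_0$ be a relatively compact open neighbourhood of $S$ in $\mathcal{Q}$.
For $v\in\mathcal{Q}_0$ and small $\delta>0$, put
\[
  \Phi_\delta(v)=\omega_0^2-\delta^2\psi,\qquad\text{where } \psi\in W_2,\quad u_i(\psi)=v_i^2 .
\]
The $v_i$ are bounded away from zero, so this differential has simple zeros, at
$t_i=\pm\delta v_i+O(\delta^2)$. Label the one with the plus sign $z_i$, and the other $z_{k+i}$.
With these labels, $\Phi_\delta$ is an open embedding of $\mathcal{Q}_0$ into the slice.

We now locate $Z$ in this chart. A point of $Z$ here is $\alpha\beta$, where $\alpha$ and $\beta$ may be taken
close to $\omega_0$. After rescaling them by reciprocal constants, we have
\[
  \alpha=\omega-\eta,\qquad\beta=\omega+\eta,
\]
with $\omega$ close to $\omega_0$ and $\eta\in W_1$ small.
The component of $\omega^2-\eta^2$ in $\omega_0H^0(K)$ has invertible derivative with respect to $\omega$.
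Hence $Z$ is transverse to the slice, and their intersection is parametrised holomorphically by $\eta$, with
$\omega=\omega_0+O(|\eta|^2)$. On it,
\[
  \delta^2v_i^2=u_i\big(\eta^2-(\omega-\omega_0)^2\big)=\eta_i^2+O(|\eta|^4).
\]
It follows that $\eta=O(\delta)$. The zero of $\alpha$ near $x_i$ is at $t_i=\eta_i+O(\delta^2)$, which fixes the
square roots: $v_i=\eta_i/\delta+O(\delta^2)$.
Thus, as $\delta\to0$, the submanifold $\Phi_\delta^{-1}(Z)$ converges to $\Lambda\cap\mathcal{Q}_0$ in the
$C^1$ topology near $S$.

By Lemma~\ref{lem:quadric}, for small $\delta$ the sphere $\Phi_\delta(S)$ contains exactly one differential
of the type that defines $Z$, and the intersection is transverse.
Since $k-2\geq2$, the sphere lifts to a marked stratum, which we may take to be $X$ by \eqref{eq:push}.
The lift meets a single $Z_\mu$, transversally in one point.

Finally, push $z_1$ around a loop of class $\nu$, and $z_{k+1}$ around a loop of class $-\nu$.
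As in \eqref{eq:push}, this preserves $\rho$ and adds $\nu$ to $\rho'$.
The images of our sphere under these mapping classes, suitably indexed, are the required $\sigma_\nu$.
\end{proof}

\subsection{Hyperelliptic loci}\label{sec:hyp}

Call the signature \eqref{eq:sig} \emph{balanced} if $r=2j\geq4$ is even, and either $b=1$, or $b=2$ and
$d_1=d_2$. The polar divisor is then $e(p+p')$, where $2e=ar-4g+4$, and where $p=p'$ if $b=1$.
Balanced surfaces of positive genus have balanced signatures.

By a \emph{hyperelliptic involution} we mean the mapping class $\iota$ of an orientation preserving involution
of $\Sigma$, with quotient a sphere, such that
\[
  \iota(p)=p',\qquad \iota(z_{2i-1})=z_{2i}\quad(1\leq i\leq j).
\]
Its fixed locus $\Teich^\iota$ is the Teichm\"uller space of a sphere with $2g+1+j+b$ marked points.
It is therefore a connected closed complex submanifold of dimension $2g-2+j+b$.
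On $\Teich^\iota$, the divisors $z_{2i-1}+z_{2i}$ and $p+p'$ belong to one pencil, and $K$ is $g-1$ times this
pencil. So $L_x$ is trivial there, and $\Teich^\iota$ lies in a marked stratum.
By Lemma~\ref{lem:period}, its codimension in that stratum is $j-1$.

Again we begin with a local model. Fix distinct positive numbers $c_1,\dots,c_r$, and let the $i$-th point
move on the parabola
\begin{equation}\label{eq:parabola}
  z_i=c_i-t_i^2+\mai t_i,\qquad t_i\in\RR .
\end{equation}
These parabolas are disjoint from each other and from $\RR_{\leq0}$.

\begin{lemma}\label{lem:parabola}
The configurations \eqref{eq:parabola} with $\sum z_i=0$ form a sphere $S$ of dimension $r-2$.
It meets the subspace $\Lambda=\{z\mid z_{2i-1}+z_{2i}=0\text{ for all }i\}$ in $2^j$ points $z^\epsilon$, indexed by
$\epsilon\in\{\pm1\}^j$, where
\[
  \arg z^\epsilon_{2i}-\arg z^\epsilon_{2i-1}=\epsilon_i\pi
\]
for arguments in $(-\pi,\pi)$. At these points, the tangent space of $S$ meets $\Lambda$ only in zero.
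\end{lemma}

\begin{proof}
The equations of $S$ are $\sum t_i=0$ and $\sum t_i^2=\sum c_i$.
Those of $\Lambda$ are $t_{2i}=-t_{2i-1}$ and $2t_{2i}^2=c_{2i-1}+c_{2i}$, and they imply the former.
Let $\epsilon_i$ be the sign of $t_{2i}$. At a solution, the derivative of $z_{2i-1}+z_{2i}$ is
\[
  -2t_{2i}(\dot t_{2i}-\dot t_{2i-1})+\mai(\dot t_{2i}+\dot t_{2i-1}),
\]
which vanishes only if $\dot t_{2i-1}=\dot t_{2i}=0$.
\end{proof}

\begin{proposition}\label{pp:hyp}
For a balanced signature, there are a marked stratum $X$, maps $\sigma_l\colon S^{r-2}\to X$ and hyperelliptic
involutions $\iota_n$ with $\Teich^{\iota_n}\subset X$, for $l,n\in\ZZ$, such that
\[
  \sigma_n\cdot\Teich^{\iota_n}=\pm1,\qquad
  \sigma_l\cdot\Teich^{\iota_n}=0\quad\text{unless } l\in\{n,n+1\}.
\]
In particular, the $\sigma_l$ are linearly independent in $H_{r-2}(X)$.
\end{proposition}

\begin{proof}
Choose an elliptic curve $E$, the quotient of $\CC$ by a large lattice, so that the configurations in $S$ lie
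well inside an embedded disc about $0$.
Choose a curve $C'$ of genus $g-1$, with an involution $\iota'$ having rational quotient.
Mark on it a fixed point $q$ of $\iota'$, and points $p$ and $p'=\iota'(p)$ different from $q$, with $p=p'$
precisely when $b=1$. Gluing $q$ to $0\in E$, we turn $S$ into a family of stable pointed curves.

Now let both pointed components vary, and smooth the node by plumbing, with parameter $s$.
This gives a family over a complex manifold $B\supset S$, which is a Kuranishi family at each point
(see \cite[Ch.~XI]{ACG}).
In the one unstable case, $g=b=1$, we omit $C'$ and $s$, and put $p=0\in E$; the smoothing step below is then
not needed.

The curves are of compact type, so their Jacobians form a family of abelian varieties over $B$.
After twisting by a multiple of the component $E$ over $s=0$, the bundles $L_x$ extend to a holomorphic section
of this family. Its value at $s=0$ is
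\[
  \Big(\mathcal{O}_{C'}\big((ar-4)q-e(p+p')\big)\otimes K_{C'}^{-2},\ \ a\sum z_i\Big)\in\Pic^0(C')\times E .
\]
Let $\overline{X}\subset B$ be its zero set. This contains $S$, since $2q\sim p+p'$ and $K_{C'}\sim(2g-4)q$.
Already on $\{s=0\}$, the section is transverse to zero.
For the second factor this is clear. The first factor is trivial if $g=1$, and otherwise we apply
Lemma~\ref{lem:period} to $C'$.
Hence, near $S$, the set $\overline{X}$ is a manifold on which $s$ is a submersion.

Let $\overline{H}\subset\overline{X}$ be the closure of the locus of smooth curves that have a hyperelliptic
involution. Such an involution extends to a stable limit, where it still acts by $-1$ on the Jacobian.
At a point of $S$, it must be $\iota'$ on $C'$ and $z\mapsto-z$ on $E$.
So $S$ can meet $\overline{H}$ only at the points $z^\epsilon$.
Near each of these, $\overline{H}$ is the fixed locus of the induced involution of the Kuranishi space.
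It is thus smooth, of codimension $j-1$ in $\overline{X}$.
A tangent vector that moves only the $z_i$ is invariant precisely when it lies in $\Lambda$.
By Lemma~\ref{lem:parabola}, and since $\dim S=2(j-1)$, the intersection of $S$ with $\overline{H}$ is
transverse in $\overline{X}$.

Move $S$, by a small isotopy in $\overline{X}$, into a level set $s=s_0\neq0$.
The resulting sphere of smooth curves meets $\overline{H}$ transversally in $2^j$ points, still indexed by
$\epsilon$. As $r-2\geq2$, it lifts to a sphere $\sigma_0$ in some marked stratum $X$.

We must show that these $2^j$ points belong to different involutions.
Let $\Sigma^\circ$ be $\Sigma$ with only the poles removed, and let $\zeta$ be the oriented loop in
$\Sigma^\circ$ given by a small circle about $0\in E$.
It is null-homologous in $\Sigma$, but it is non-trivial in the free group $\pi_1(\Sigma^\circ)$.
So its powers are pairwise non-conjugate.
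Join $z_{2i-1}$ to $z_{2i}$ by a path $\eta_i$ in the disc about $0$, avoiding $\RR_{\leq0}$ and the plumbing
region. These paths vary continuously over the sphere, and so define fixed homotopy classes of paths in
$\Sigma^\circ$.

For any hyperelliptic involution $\iota$, the concatenation $\eta_i\cdot\iota(\eta_i)$ is a loop, whose free
homotopy class in $\Sigma^\circ$ is an invariant of $\iota$.
At the intersection point indexed by $\epsilon$, the involution is close to $z\mapsto-z$ along the paths.
By Lemma~\ref{lem:parabola}, its invariants are therefore
$(\zeta^{\epsilon_1},\dots,\zeta^{\epsilon_j})$.

Let $\sigma_l$ be obtained from $\sigma_0$ by pushing $z_1$ around $\zeta$, so that $\eta_1$ winds $l$ more
times about $0$. By \eqref{eq:push}, it also lies in $X$. The involutions that it meets have invariants
\[
  (\zeta^{2l+\epsilon_1},\zeta^{\epsilon_2},\dots,\zeta^{\epsilon_j}).
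\]
Let $\iota_n$ be the involution met by $\sigma_n$ at $\epsilon=(1,\dots,1)$.
Then $\sigma_n$ meets $\Teich^{\iota_n}$ exactly once, and $\sigma_l$ can meet it only if $2l\pm1=2n+1$.
This gives the stated intersection numbers.
For the last claim, pair a non-trivial linear combination of the $\sigma_l$ with $\Teich^{\iota_n}$, where $n$ is
the largest index that occurs.
\end{proof}

\subsection{The first non-zero homotopy group}\label{sec:first}

It remains to compare the degrees of these spheres with the range in Corollary~\ref{cor:conn}.

\begin{theorem}\label{thm:bordered}
Let $\surf$ be an unpunctured marked surface of genus $g\geq1$ with $\aleph\geq2g+2$.
Then $\Stap(\surf)$ is $(\aleph-2g-1)$-connected.
If $\surf$ is balanced, in which case $\aleph\geq2g+2$ is automatic, then the image of
\[
  \pi_{\aleph-2}\Stap(\surf)\to H_{\aleph-2}\big(\Stap(\surf)\big)
\]
has infinite rank.
\end{theorem}

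\begin{proof}
Corollary~\ref{cor:conn} applies with $a=1$, $r=\aleph$ and $c=2g-2$.
Hence $\Stap(\surf)\simeq X$, by Lemma~\ref{lem:stab}, and the first claim follows.
A balanced surface has $\aleph\geq4g$. Its marked strata are all isomorphic, so the second claim is
Proposition~\ref{pp:hyp}.
\end{proof}

\begin{theorem}\label{thm:large}
Consider a balanced signature of genus $g\geq1$, with $r\geq2g+2$ zeros of order $a$, where
$\lcm(2,a)>4g-4$. Then every marked stratum is $(r-3)$-connected.
For the marked stratum $X$ of Proposition~\ref{pp:hyp}, the group $\pi_{r-2}(X)$ has infinite rank.
\end{theorem}

\begin{proof}
Apply Corollary~\ref{cor:conn}, with $c=0$, and Proposition~\ref{pp:hyp}.
\end{proof}

Strata with zeros of higher order are also covered by spaces of stability conditions (see \cite{CHQ}),
to which Theorem~\ref{thm:large} transfers by the argument of Lemma~\ref{lem:stab}.
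We come finally to the main result.

\begin{theorem}\label{thm:closed}
Let $\surf$ be a closed surface of genus $g\geq3$.
Then $\Stap(\surf)$ is $(2g-5)$-connected, and intersection with the loci $Z_\mu$ gives a surjection
\[
  \pi_{2g-4}\Stap(\surf)\longrightarrow\bigoplus_{\mu\in H_1(\Sigma)}\ZZ .
\]
In particular, its first non-zero homotopy group is in degree $2g-4$ and has infinite rank.
\end{theorem}

\begin{proof}
Here $a=1$ and $r=4g-4$, so that $r\geq2g+2$ and $c=2g-2$.
By Corollary~\ref{cor:conn}, the marked stratum $X$ is $(2g-5)$-connected.
By Lemma~\ref{lem:stab}, it is homotopy equivalent to $\Stap(\surf)$.
A sphere meets only finitely many $Z_\mu$, because $\rho'$ is bounded on it, so the displayed map is well defined.
It is surjective by Proposition~\ref{pp:products}.
\end{proof}

In terms of the classical moduli space, this reads as follows.

\begin{corollary}\label{cor:moduli}
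For $g\geq3$, let $\mathcal{P}_g$ be the orbifold of holomorphic quadratic differentials of genus $g$ with
$4g-4$ labelled simple zeros. Then $\Stap(\surf)$ is its universal cover.
Thus $\pi_j(\mathcal{P}_g)=0$ for $2\leq j<2g-4$, while $\pi_{2g-4}(\mathcal{P}_g)$ has infinite rank.

Furthermore, consider the subvariety of $\mathcal{P}_g$ on which the first $2g-2$ zeros form a canonical divisor.
Its class in $H^{2g-4}(\mathcal{P}_g;\mathbb{Q})$ is non-zero, and does not lie in the image of the rational
cohomology of $\pi_1(\mathcal{P}_g)$.
\end{corollary}

\begin{proof}
The spaces $Q(X)$ together cover $\mathcal{P}_g$, and are permuted transitively by deck transformations,
by \eqref{eq:push}. So $\Stap(\surf)$ is a covering space of $\mathcal{P}_g$, and the first part follows from
Theorem~\ref{thm:closed}.
The preimage of the subvariety in $\Stap(\surf)$ is the preimage of $Z$.
Its class therefore takes the value $\pm1$ on each sphere of Proposition~\ref{pp:products}, whereas a class
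pulled back from the classifying space of $\pi_1(\mathcal{P}_g)$ vanishes on all spheres of dimension at least two.
\end{proof}

\end{document}
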